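\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Be}{\mathbb{B}_e}
\newcommand{\Bp}{\mathbb{B}^+_{\mathrm{dR}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Qpbreve}{\breve{\mathbb{Q}}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
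\DeclareMathOperator{\Spa}{Spa}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title[The classification of bi-analytic spaces]{The classification of bi-analytic spaces: a converse to Faltings' isomorphism of towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An infinite level basic local Shimura variety is a $p$-adic Lie cover of a smooth rigid analytic variety in two different ways, and the two groups commute. We prove a converse. For any diamond with two such commuting presentations, we construct a canonical isomorphism between the two Lie algebras over Fontaine's ring $B_e$, with at most simple poles. When the groups are semisimple and the diamond is perfectoid, we deduce that it is \'etale over an infinite level basic local Shimura variety. For arbitrary groups we obtain an analog of Lie's correspondence, in which germs are classified by Lie algebras in the category of $p$-adic Hodge structures. No Hodge-theoretic hypothesis and no descent to a $p$-adic field is assumed. We also characterize basic local Shimura varieties as the towers with maximal semisimple symmetry, and show that a non-basic local Shimura variety has no dual tower, even locally.
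\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Fix a complete algebraically closed extension $C$ of $\QQ_p$. Faltings \cite{Fal} discovered that the Lubin--Tate and Drinfeld towers have the same limit (see also \cite{Far08,SW13}). More generally, every basic local Shimura variety has a dual tower with the same limit \cite[Corollary 23.3.2]{SW20}. Howe and Klevdal \cite{HK2} regard the two towers as two analytic structures on one diamond and prove an Ax--Lindemann theorem comparing them. They propose that this belongs to a theory of \emph{bi-analytic geometry}, a local counterpart of the bi-algebraic geometry of complex period domains, and develop the proposal in \cite{HK3}.

In these works the underlying spaces are supplied by $p$-adic Hodge theory, and the general notion of an analytic structure on a diamond is left open \cite[\S1.2]{HK2}. It is natural to ask which spaces carry two such structures. There would seem to be a great deal of freedom, since already a disc has infinite dimensional families of $p$-adic Lie covers and an infinite dimensional group of automorphisms. We show that there is almost none. The existence of the second tower produces the period matrix, the isocrystal and the minuscule cocharacter.

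\subsection{The uniformization theorem}

\begin{definition}\hfill
\begin{itemize}
\item A \emph{tower} is a pro-\'etale $K$-torsor $X\to Y$, where $Y$ is a smooth rigid analytic variety over $C$ and $K$ is a compact $p$-adic Lie group acting on the right.
\item A \emph{symmetry group} of the tower is a compact $p$-adic Lie group $K'$ with a continuous left action on the diamond $X$, over $C$, that commutes with $K$.
\item We call $(X,K,K')$ a \emph{twin tower} if, moreover, $X\to Y':=K'\backslash X$ is a $K'$-torsor over a smooth rigid analytic variety.
\item We say that $X$ \emph{contains no disc} if every map from the closed unit disc to $X$ is constant. This holds if $X$ is perfectoid (Corollary \ref{cor.perfectoid}).
\end{itemize}
We always write $\fg=\Lie K$ and $\fh=\Lie K'$.
\end{definition}

\begin{example}
Let $(G,b,[\mu])$ be a local Shimura datum, so that $G/\QQ_p$ is connected reductive and $[\mu]$ is minuscule, and let $\MM=\MM_{b,[\mu],C}$ be the infinite level space. If $b$ is basic, then $\MM$ is a twin tower for any compact open subgroups of $G(\QQ_p)$ and $G_b(\QQ_p)$.
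\end{example}

Let $\bar\fg$ and $\bar\fh$ be the quotients of $\fg$ and $\fh$ by their radicals, and let $G=\Aut(\bar\fg)^\circ$ be the adjoint group. After shrinking $K$ and $K'$ and passing to a connected component, we can always arrange the following:
\begin{equation}\label{eq.standing}
Y\text{ is connected, and $K$ acts on $\bar\fg$ through }G(\QQ_p).
\end{equation}

\begin{maintheorem}\label{main.A}
Let $(X,K,K')$ be a twin tower satisfying \eqref{eq.standing}. There are a basic local Shimura datum $(G,b,[\mu])$ with $\Lie G_b=\bar\fh$ and a map
\[ f\colon X\to \MM=\MM_{b,[\mu],C} \]
that is equivariant for $K\to G(\QQ_p)$ and $K'\to G_b(\QQ_p)$. The induced maps $Y\to\MM/K$ and $Y'\to K'\backslash\MM$ are smooth. If $\fg$ is semisimple and $X$ contains no disc (for example, if $X$ is perfectoid), then $f$ is \'etale.
\end{maintheorem}

The last hypothesis cannot be dropped, since the product of a twin tower with a disc is a twin tower. In general the fibers of $f$ are twin towers whose Lie algebras are solvable.

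\begin{maincorollary}\label{main.B}\hfill
\begin{enumerate}
\item Let $X$ be a connected twin tower with $\dim Y=1$ and $\fg\neq0$ semisimple. Then $X$ is \'etale over the adjoint form of the infinite level Lubin--Tate space for $\GL_2(F)$, for a finite extension $F/\QQ_p$. Its two towers are pulled back, up to finite covers, from those of Lubin--Tate and Drinfeld.
\item Let $(G,b,[\mu])$ be a local Shimura datum with $b$ not basic, and let $K\leq G(\QQ_p)$ be compact open. No non-empty $K$-stable open subset of $\MM_{b,[\mu],C}$ has a symmetry group that makes it a twin tower.
\end{enumerate}
\end{maincorollary}

The Ax--Lindemann theorem of \cite{HK2} is restricted to basic $b$ because only then does the Hodge--Tate period map give a second tower. Part (2) shows that there is no substitute for it in the non-basic case.

\subsection{Arbitrary groups}
Let $B_e$ be the ring of functions on the Fargues--Fontaine curve that are regular away from the point $\infty$ defined by $C$.

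\begin{definition}
A \emph{twin datum} is a triple $(\fg,\fh,\xi)$, where $\fg$ and $\fh$ are finite dimensional Lie algebras over $\QQ_p$ and $\xi\colon\fh\otimes B_e\to\fg\otimes B_e$ is an isomorphism of Lie algebras such that $\xi$ and $\xi^{-1}$ have at most simple poles at $\infty$. We write $d(\xi)$ for the rank of the residue $\res\xi\colon\fh_C\to\fg_C$.
\end{definition}

In the language of \cite{HK1}, the lattice $\xi(\fh\otimes B^+_{\mathrm{dR}})$ makes $\fg$ a Lie algebra in the category of $p$-adic Hodge structures of weight zero, with Hodge--Tate filtration in degrees $-1,0,1$. This is the $p$-adic form of Deligne's first axiom for a Hermitian symmetric domain \cite{Del}.

Besides taking a product with a disc, there is a second cheap way to make twin towers: if $K$ is commutative, any tower is a twin tower with $K'=K$. To exclude it, call a function on a quasi-compact open subset of $X$ \emph{bi-analytic} if it is fixed by open subgroups of both $K$ and $K'$. We say that $X$ is \emph{irredundant} if it contains no disc and all bi-analytic functions are locally constant.

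\begin{maintheorem}\label{main.C}\hfill
\begin{enumerate}
\item To a twin tower $X$ and a point $x\in X(C)$ above $y\in Y(C)$ there is canonically attached a twin datum $(\fg,\fh,\xi_x)$, and $d(\xi_x)\leq\dim_yY$. In particular, $\fg\otimes\Qpbar\cong\fh\otimes\Qpbar$.
\item Say that $X$ is \emph{minimal} at $x$ if $d(\xi_x)=\dim_yY$. An irredundant twin tower is minimal above a dense open subset of $Y$.
\item The assignment $(X,x)\mapsto(\fg,\fh,\xi_x)$ is a bijection from pointed twin towers that are minimal at the base point, up to local isomorphism, to twin data up to isomorphism.
\end{enumerate}
\end{maintheorem}

Here a local isomorphism is a pointed isomorphism of open neighborhoods, equivariant along isomorphisms between open subgroups of the groups involved. For semisimple Lie algebras the germs in (3) are those of basic local Shimura varieties. For commutative Lie algebras they are germs of the Banach--Colmez spaces of sections of $\fg\otimes\OO+\xi(\fh\otimes\OO)$, that is, of universal covers of $p$-divisible groups. Unlike Theorem \ref{main.A}, this classification is local, and it does not describe the germs at non-minimal points.

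\subsection{Towers with maximal symmetry}
Most of our construction needs only one tower and a symmetry group. If the symmetry group is large enough, the second tower comes for free.

\begin{maintheorem}\label{main.D}
Let $X\to Y$ be a tower that satisfies \eqref{eq.standing} and contains no disc. Let $K'$ be a symmetry group that acts on $Y$ with finite kernel, and suppose $\fh$ is semisimple. Then $\fh\otimes\Qpbar$ embeds in $\fg\otimes\Qpbar$, so that $\dim K'\leq\dim K$. If equality holds, then $X$ is equivariantly \'etale over an infinite level basic local Shimura variety with $\Lie G=\fg$ and $\Lie G_b=\fh$.
\end{maintheorem}

Semisimplicity is needed: the universal cover of $\widehat{\GG}_m$ has symmetry groups of translations of every dimension.

\subsection{Comparison with other results}
The known results on dual towers, such as \cite{Fal,Far08,SW13,SW20,HK2,DN}, concern towers built from $p$-divisible groups or shtukas. We are not aware of an earlier result in the converse direction. The nearest in spirit is the classification of $p$-divisible rigid analytic groups and of $p$-divisible groups over $\OO_C$ by linear algebra \cite{Far19,SW13}.

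Towers with a symmetry group were studied by Dospinescu and Rodr\'iguez Camargo \cite{DRC}. Generalizing a result of Pan \cite{Pan2}, they show that the $K$-locally analytic vectors in the period sheaves $\mathbb{B}_I$ are $K'$-locally analytic. For dual local Shimura varieties, they also match the infinitesimal actions of the two Levi subalgebras. Proposition \ref{prop.derivative} below expresses the action of $\fh$ on equivariant functions through that of $\fg$, for an arbitrary tower.

Howe \cite{How} attaches to a tower a Banach--Colmez tangent space, an extension of $T_yY$ by $\fg$ governed by the geometric Sen morphism of Pan \cite{Pan1} and Rodr\'iguez Camargo \cite{RC}. This picture guided our work, and $\xi$ should be thought of as the derivative of an orbit map with values in that tangent space. However, the tangent space of \cite{How} depends on the presentation of $X$ as a tower, and our main task is to compare two presentations. We do not use the results of \cite{DRC,How,Pan1,RC}. Finally, the first assertion of Theorem \ref{main.D} is modeled on Zimmer's embedding theorem for automorphism groups of geometric structures \cite{Zim}.

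\subsection{Outline of the proof}
Over a disc of radius $p^{-n}$, the monodromy of a tower is trivial modulo nearly $p^n$, and is therefore commutative modulo nearly $p^{2n}$. Kummer theory then gives a coordinate on $X$, accurate to nearly $p^{2n}$, with values in $\fg\otimes\UU$. Here $\UU$ is the space of functions on the Fargues--Fontaine curve with at most a simple pole at $\infty$. Differentiating the orbits of $K'$ in this coordinate gives $\xi\colon\fh\to\fg\otimes\UU$.

To prove identities for $\xi$, we evaluate it at the \emph{other} points of the curve. The structure sheaf of another untilt has only constant sections on a disc, and we use a quantitative form of this fact. Applied on $Y$, it shows that $\xi$ respects brackets. Applied on $Y'$, it shows that the map obtained by exchanging the two towers is inverse to $\xi$. For an adjoint group, such a $\xi$ is a minuscule modification between two basic bundles, that is, a point of a basic local Shimura variety.

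\subsection{Outline}
In \S\ref{s.prelim} we recall the period sheaves and prove the estimate just mentioned. In \S\ref{s.linear} we construct $\xi$, and in \S\ref{s.comparison} we prove the two identities. Theorem \ref{main.A}, Corollary \ref{main.B} and Theorem \ref{main.D} are proved in \S\ref{s.unif}, and Theorem \ref{main.C} in \S\ref{s.lie}.

\subsection{Notation}
Rigid analytic varieties are separated and are identified with their diamonds \cite[Proposition 10.2.3]{SW20}. Sheaves are $v$-sheaves on perfectoid spaces over $C$. We fix embeddings of $\Qpbreve$ and $\Qpbar$ in $C$, and normalize $|p|=1/p$. We write $\DD$ for a closed unit polydisc with coordinates $z=(z_1,\dots,z_d)$, and $\DD_n\subseteq\DD$ for the polydisc $|z_i|\leq p^{-n}$. A quantity depending on $n$ is $O(p^{\alpha n})$ if it is divisible by $p^{\lfloor\alpha n\rfloor-a}$, for the evident integral structure and a constant $a$ independent of $n$.

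\section{Preliminaries}\label{s.prelim}

\subsection{Period sheaves}
We refer to \cite{FF} and \cite[Chapter II]{FS} for the following. Let $\Be$ be the sheaf of functions on the relative Fargues--Fontaine curve that are meromorphic along $\infty$ and regular elsewhere. Then $\Be\cap\Bp=\QQ_p$. A section of $\Be$ vanishes on a closed set, and it is zero if it vanishes at all rank one geometric points. The ring $B_e=\Be(C)$ is a principal ideal domain with units $\QQ_p^\times$, and $\QQ_p$ is algebraically closed in its fraction field.

Fix $\epsilon=(1,\zeta_p,\dots)\in C^\flat$ and $t=\log[\epsilon]$. Let $\UU\subset\Be$ be the subsheaf of functions with at most a simple pole. Its sections are the $\log[u]/t$, where $u$ is a principal unit of the tilt, and there is an exact sequence
\[ 0\to\QQ_p\to\UU\xrightarrow{\res}\OO\to0,\qquad \res(\log[u]/t)=\log u^\sharp. \]
The map $u\mapsto(u^{1/p^N})^\sharp$ identifies $\UU/p^N\ZZ_p$ with the open disc $\widehat{\GG}_m$ of principal units, and under this identification $\res$ is $p^N\log$. Let $\UU^\circ\subset\UU$ be defined by $u^\sharp\in1+p^2\OO^+$. It is an extension of $p^2\OO^+$ by $\ZZ_p$. Thus, for $S$ strictly totally disconnected, $\UU(S)$ is a $\QQ_p$-Banach space with unit ball $\UU^\circ(S)$.

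Each closed point $\natural$ of the curve is represented by an untilt $C^\natural$ of $C^\flat$. A perfectoid space $S/C$ then has an untilt $S^\natural/C^\natural$, and we write $\OO^\natural$ and $\OO^{\natural+}$ for the resulting structure sheaves. Thus $\OO^\infty=\OO$. For $\natural\neq\infty$ we have $\log\epsilon^\natural\neq0$, and evaluation at $\natural$ is a ring map $\Be\to\OO^\natural$, $v\mapsto v^\natural$. There is a constant $\rho<1$, depending on $\natural$, such that
\begin{equation}\label{eq.rho}
|u^\sharp-1|\leq|p|\quad\Longrightarrow\quad|u^\natural-1|\leq\rho.
\end{equation}
In particular, evaluation at $\natural$ is bounded on $\UU^\circ$.

\subsection{Lie groups and their actions}\label{ss.groups}
Choose a small $K$-stable lattice $\fk\subset\fg$ with $[\fk,\fk]\subseteq p^2\fk$, and put $K_j=\exp(p^j\fk)$. These are open normal subgroups, and $K_{j+1}$ consists of the $p$-th powers of elements of $K_j$. For $j\leq N\leq2j$, the logarithm is a group isomorphism $K_j/K_N\cong p^j\fk/p^N\fk$. Define $\fk'\subset\fh$ and $K'_j$ in the same way.

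Suppose $K'$ acts continuously on $Y$, and let $Y_0\subseteq Y$ be an affinoid open. An open subgroup of $K'$ stabilizes $Y_0$ and acts continuously on $\OO(Y_0)$. Since $\OO(Y_0)^\circ$ is topologically of finite type over $\OO_C$, a smaller open subgroup acts trivially on it modulo $p^2$. Taking $p$-th powers, we find a constant $c$ such that
\begin{equation}\label{eq.action}
K'_{m}\text{ acts trivially on }\OO(Y_0)^\circ/p^{m-c}\qquad(m\geq c).
\end{equation}
Thus small elements of $K'$ act by exponentials of vector fields. We write $\eta_Y$ for the vector field attached to $\eta\in\fh$, and extend this notation linearly to sections of $\fh\otimes\OO_Y$.

\subsection{An oscillation estimate}
Period sheaves have only constant sections on a polydisc away from $\infty$ (cf.\ \cite{LB}). We need a quantitative version, which comes from the usual computation on the perfectoid torus.

\begin{lemma}\label{lem.osc}
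For each $\natural$ there is a constant $a$ with the following property. Let $f$ be a section of $\OO^\natural/p^N\OO^{\natural+}$ on $\DD$ that vanishes at the origin.
\begin{enumerate}
\item If $\natural\neq\infty$, then $f|_{\DD_1}$ is divisible by $p^{N-a}$.
\item If $\natural=\infty$ and $f$ is divisible by $p^M$, then $f|_{\DD_1}$ is divisible by $p^{\min(M+1,N-a)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $T_i=1+z_i$ and let $\TT\subseteq\DD$ be the torus $|T_i|=1$. It contains $\DD_1$. Let $\TT_\infty\to\TT$ be the perfectoid $\ZZ_p^d$-cover obtained by extracting $p$-power roots of the $T_i$. Then
\[ \OO^\natural(\TT_\infty)=C^\natural\langle U_1^{\pm1/p^\infty},\dots,U_d^{\pm1/p^\infty}\rangle,\qquad U_i=(T_i^\flat)^\natural, \]
and the $i$-th generator of $\ZZ_p^d$ multiplies $U^\alpha$ by $(\epsilon^{\alpha_i})^\natural$. The group $H^1_v(\TT_\infty,\OO^{\natural+})$ is almost zero \cite[Proposition 8.8]{Sch}. Hence, modulo $p^{N-1}$, the pullback of $f$ lifts to a function $\sum_{\alpha\in\ZZ[1/p]^d}c_\alpha U^\alpha$. Invariance of $f$ gives
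\begin{equation}\label{eq.coeff}
|c_\alpha|\,|(\epsilon^{\alpha_i})^\natural-1|\leq p^{1-N}\qquad\text{for all $\alpha$ and $i$}.
\end{equation}

Suppose $\natural\neq\infty$. The logarithm of $(\epsilon^{\alpha_i})^\natural$ is $\alpha_i\log\epsilon^\natural$, so
\[ |(\epsilon^{\alpha_i})^\natural-1|\geq\min(|p|,|\alpha_i\log\epsilon^\natural|). \]
Put $\|\alpha\|=\min(1,\max_i|\alpha_i|)$. For $\alpha\neq0$ we get $|c_\alpha|\leq Ap^{-N}/\|\alpha\|$, with $A$ depending only on $\natural$. Above $\DD_1$ we have $|U_i-1|\leq\rho$ by \eqref{eq.rho}, hence $|U^\alpha-1|\leq A'\|\alpha\|$ with $A'$ depending only on $\rho$. So, above $\DD_1$, our function is within $AA'p^{-N}$ of the constant $\sum c_\alpha$. Evaluating above the origin gives (1).

Suppose $\natural=\infty$. If $\alpha\notin\ZZ^d$, then some $(\epsilon^{\alpha_i})^\sharp$ is a non-trivial root of unity, and \eqref{eq.coeff} gives $|c_\alpha|\leq p^{2-N}$. If $\alpha\in\ZZ^d$, then $|c_\alpha|\leq\max(p^{-M},p^{1-N})$, and $|T^\alpha-1|\leq|p|$ on $\DD_1$. This gives (2).
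\end{proof}

\begin{corollary}\label{cor.perfectoid}
For $\natural\neq\infty$, every section of $\OO^\natural$ on $\DD$ is constant on $\DD_1$. A tower whose total space is perfectoid contains no disc.
\end{corollary}
\begin{proof}
For the first claim, let $N\to\infty$. Near the origin, a map from the disc to a perfectoid $X$ lands in an affinoid perfectoid open $U$. It is determined there by the pullback of $\OO^\natural(U)$, so it is constant on a smaller disc. Its projection to $Y$ is therefore constant on the whole disc. The fibers of $X\to Y$ are profinite, so the map itself is constant.
\end{proof}

\section{Linearizing a tower}\label{s.linear}

In this section $X\to Y$ is a tower and $K'$ is a symmetry group. We put
\[ \GG_N=(\fg\otimes\UU)/p^N\fk\cong\widehat{\GG}_m^{\dim\fg},\qquad \VV=\fk\otimes\UU^\circ. \]
Divisibility in $\fg\otimes\UU$ is measured with respect to $\VV$.

\subsection{Kummer charts}
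Let $S$ be a strictly totally disconnected perfectoid space over $C$. In this subsection and the next, polydiscs are taken over $S$.

\begin{definition}
Let $P\to\DD$ be a $K_j$-torsor, and let $x\in P(S)$ lie above the origin. A map $\lambda\colon P\to\GG_N$ is \emph{normalized} if $\lambda(x)=0$ and $\lambda(x'k)=\lambda(x')+\log k$ for $k\in K_j$. A \emph{chart} is a normalized map with $N=2j$.
\end{definition}

\begin{lemma}\label{lem.chart}\hfill
\begin{enumerate}
\item There exists a chart on $P$.
\item Two normalized maps to $\GG_N$ agree modulo $p^N\VV$ above $\DD_2$. In particular, a chart is divisible by $p^j$ above $\DD_2$.
\item For $m\leq j$, the restriction of $P$ to $\DD_{m+2}$ has a unique reduction to $K_{j+m}$ containing $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pointed torsor $P/K_{2j}$ is a product of $\mu_{p^j}$-torsors. Suppose first that $S$ is a geometric point. Since Tate algebras are factorial, these torsors are obtained by extracting $p^j$-th roots of units $u_i$. We may assume that $u_i(0)=1$ and that the $u_i$ are polynomials. Their non-constant coefficients are then topologically nilpotent. For general $S$ the connected components are geometric points, and this description spreads out from a component to a clopen neighborhood. It therefore holds over $S$. The roots of the $u_i$ that equal $1$ at $x$ are the coordinates of a chart. This proves (1).

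On $\DD_{m+2}$ we have $u_i\in1+p^{m+2}\OO^+$, so $u_i$ has a $p^m$-th root that equals $1$ at the origin. This gives the reduction in (3). It is unique because polydiscs are connected.

The difference of two normalized maps descends to a map $\DD\to\GG_N$ that vanishes at the origin. Its coordinates lie in $1+p^2\OO^+$ on $\DD_2$, which is the first claim of (2). The second follows because the zero map to $\GG_j$ is normalized.
\end{proof}

\subsection{The derivative of a symmetry}\label{ss.xi}
Let $x\in X(S)$ have image $y\in Y(S)$. Working locally on $S$, we may assume that $y$ lands in an affinoid $Y_0$ with \'etale coordinates. A small tube around the diagonal of $Y_0\times Y_0$ pulls back to a polydisc $\DD\subset Y\times S$ centered at $y$. After shrinking $\DD$ and rescaling its coordinates $z$, the finite \'etale cover $X/K_{18}$ has a section over $\DD$ through $x$. By Lemma \ref{lem.chart}(3) with $m=18$, the torsor $X$ reduces to $K_{18+18i}$ over $\DD_{20i}$ for all $i\geq0$. Put
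\[ j(n)=\lfloor 9n/10\rfloor. \]
Then $X|_{\DD_n}$ has a unique reduction $X_n$ to $K_{j(n)}$ containing $x$, and $X_{n+1}\subseteq X_n$. Choose charts
\[ \lambda_n\colon X_n\to\GG_{2j(n)}. \]
The ratio $9/10$ has no significance beyond being close enough to $1$.

\begin{lemma}\label{lem.stable}
There is a constant $c\geq0$ such that $K'_{n+c}$ preserves $X_n$ and $X_{n+2}$ for all $n\geq0$.
\end{lemma}
\begin{proof}
By continuity and \eqref{eq.action}, there is a $c_0$ such that $K'_{c_0}$ preserves the quasi-compact open $X_0$ and $K'_{n+c_0}$ preserves $\DD_{n+1}$ for all $n$. Suppose inductively that $K'_{n+c_0}$ preserves $X_n$. It then permutes the reductions of $X_n|_{\DD_{n+1}}$ to $K_{j(n+1)}$. These form a torsor under the group of locally constant maps $S\to K_{j(n)}/K_{j(n+1)}$, which is commutative and killed by $p$. As $K'$ commutes with $K$, it acts on this torsor by translations. Hence $p$-th powers act trivially, and $K'_{n+1+c_0}$ preserves $X_{n+1}$. Take $c=c_0+2$.
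\end{proof}

\begin{proposition}\label{prop.xi}
There is a unique morphism $\xi\colon X\to\Hom(\fh,\fg)\otimes\UU$ such that, for all $x\in X(S)$ and all choices as above,
\begin{equation}\label{eq.key}
\lambda_n(\gamma x')=\lambda_n(x')+\xi_x(\log\gamma)+O(p^{1.8n})
\end{equation}
on $X_{n+2}$, uniformly in $\gamma\in K'_{n+c}$. It is functorial: if $f\colon X^{(1)}\to X^{(2)}$ is a map of towers, equivariant along homomorphisms $\alpha$ of the structure groups and $\beta$ of the symmetry groups, then
\[ \xi^{(2)}_{f(x)}\circ d\beta=d\alpha\circ\xi^{(1)}_x. \]
In particular,
\begin{equation}\label{eq.equiv}
\xi_{\gamma xk}=\Ad(k)^{-1}\circ\xi_x\circ\Ad(\gamma)^{-1}\qquad(k\in K,\ \gamma\in K').
\end{equation}
\end{proposition}
\begin{proof}
For $\gamma\in K'_{n+c}$, the map $x'\mapsto\lambda_n(\gamma x')-\lambda_n(\gamma x)$ is another chart on $X_n$. By Lemma \ref{lem.chart}(2),
\begin{equation}\label{eq.additive}
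\lambda_n(\gamma x')\equiv\lambda_n(x')+\lambda_n(\gamma x)\pmod{p^{2j(n)}\VV}\qquad\text{on }X_{n+2}.
\end{equation}
Thus $\gamma\mapsto\lambda_n(\gamma x)$ is a homomorphism
\[ a_n\colon K'_{n+c}\to p^{j(n)}\VV(S)/p^{2j(n)}\VV(S). \]
Its target is killed by $p^{j(n)}$, so it factors through $K'_{n+c}/K'_{n+c+j(n)}$. The logarithm is a homomorphism on this quotient. Therefore
\[ \ell_n(\eta)=p^{-n-c}a_n(\exp(p^{n+c}\eta)) \]
is a $\ZZ_p$-linear map from $\fk'$ to $(\fg\otimes\UU(S))/p^{2j(n)-n-c}\VV(S)$.

By Lemma \ref{lem.chart}(2) again, $a_{n+1}$ and $a_n$ agree on $K'_{n+1+c}$ modulo $p^{2j(n)}$. Hence $\ell_{n+1}-\ell_n=O(p^{0.8n})$. The $\ell_n$ converge to a linear map $\xi_x\colon\fh\to\fg\otimes\UU(S)$, with $\xi_x-\ell_n=O(p^{0.8n})$. Together with \eqref{eq.additive} this gives \eqref{eq.key}, which in turn determines $\xi_x$.

Now let $f$ be as in the statement, and make arbitrary choices for both towers. There is a constant $e$ such that, for all $n$, the map on bases carries $\DD^{(1)}_{n+e}$ into $\DD^{(2)}_n$, and $d\alpha$ carries $p^{j(n+e)}\fk^{(1)}$ into $p^{j(n)}\fk^{(2)}$. By uniqueness of reductions, $f(X^{(1)}_{n+e})\subseteq X^{(2)}_n$. The maps $\lambda^{(2)}_n\circ f$ and $d\alpha\circ\lambda^{(1)}_{n+e}$ differ by a map $\DD^{(1)}_{n+e}\to\GG^{(2)}_{2j(n)}$ that vanishes at the origin. So they agree up to $O(p^{1.8n})$ on $X^{(1)}_{n+e+2}$. Evaluate at $\exp(p^{n+e'}\eta)x$, for a large constant $e'$, divide by $p^{n+e'}$, and let $n\to\infty$. This gives functoriality.

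The case $f=\mathrm{id}$ shows that $\xi_x$ is independent of all choices. It is therefore compatible with pullback in $S$. Strictly totally disconnected spaces form a basis of the $v$-topology, so $\xi$ is a morphism of sheaves. The case $f(x)=\gamma xk$ gives \eqref{eq.equiv}.
\end{proof}

The construction commutes with extension of the field $C$. To prove an identity for $\xi$, it is therefore enough to prove it at $C$-points for every $C$. From now on $S=\Spa C$.

\subsection{The residue}
A map $f\colon\DD_n\to\GG_N$ that vanishes at the origin has $\res f=p^N\log u$, where $u$ is a tuple of units with $u(0)=1$. Hence its derivative $d_0(\res f)$, in the coordinates $z$, is divisible by $p^{N-n}$. Moreover, for $l\geq n+2$,
\begin{equation}\label{eq.taylor}
\res f\equiv d_0(\res f)\cdot z\pmod{p^{N+2(l-n)-1}}\qquad\text{on }\DD_l.
\end{equation}
The function $\res\lambda_n$ is analytic on $\DD_n$, because $\lambda_n$ descends to a map $\DD_n\to\GG_{j(n)}$. Applying the first observation to $\lambda_{n+1}-\lambda_n$, we see that the limit
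\[ \theta_x=\lim_n d_0(\res\lambda_n)\colon T_yY\to\fg_C \]
exists, with error $O(p^{0.8n})$. As in the proof of Proposition \ref{prop.xi}, it is independent of choices and functorial in the tower. We expect that $\theta$ is the geometric Sen morphism up to sign, but we will not need this.

\begin{lemma}\label{lem.theta}\hfill
\begin{enumerate}
\item For $\eta\in\fh$ we have $\res\xi_x(\eta)=\theta_x(\eta_Y)$.
\item If $\lambda$ is a chart on a pointed $K_j$-torsor $(P,x)$ over $\DD$, with $j\geq18$, then $d_0(\res\lambda)\equiv\theta_x\pmod{p^{2j-20}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $l=\lfloor1.3n\rfloor$ and $\gamma=\exp(p^l\eta)$. Then $z(\gamma y)=p^l\eta_Y+O(p^{2l})$. By \eqref{eq.taylor} with $N=j(n)$,
\[ \res\lambda_n(\gamma x)=p^l\theta_x(\eta_Y)+O(p^{1.5n}). \]
Compare with \eqref{eq.key} and divide by $p^l$.

For (2), choose charts on the reductions of $P$ to $K_{j+18i}$ over $\DD_{20i}$, starting with $\lambda$ for $i=0$. The derivatives of the residues of the $i$-th and $(i+1)$-st charts agree modulo $p^{2j+36i-20(i+1)}$. Comparison with $\lambda_{20i}$ shows that these derivatives converge to $\theta_x$.
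\end{proof}

\subsection{Producing discs}

\begin{lemma}\label{lem.trivial}
Let $P\to\DD$ be a tower such that $\theta$ vanishes at every $C$-point. Then $P$ is trivial over a smaller polydisc around the origin.
\end{lemma}
\begin{proof}
Fix a point above the origin. Suppose $P$ has a reduction to $K_j$ through this point over the polydisc of radius $r\in p^\QQ$, with $j\geq24$. Rescale this polydisc to have radius $1$, and choose a chart $\lambda$. Subtracting a constant makes $\lambda$ a chart at any other $C$-point. By Lemma \ref{lem.theta}(2), the derivative of $\res\lambda=p^j\log u$ is then divisible by $p^{2j-20}$ everywhere. So the coefficients of total degree $k$ in $\log u$ have absolute value at most $kp^{20-j}$.

Let $\delta=p^{23-j}$. Since $kp^{-\delta k}\leq1/\delta$, we have $|\log u|\leq p^{-3}$ on the polydisc of radius $p^{-\delta}$. There $\exp(p^{-1}\log u)$ converges, and it is a $p$-th root of $u$ because it is one near the origin. Thus $P$ reduces to $K_{j+1}$ over the polydisc of radius $rp^{-\delta}$ in the original coordinates. The sum $\sum_jp^{23-j}$ converges. Hence $P$ has nested reductions to all the $K_j$ over a polydisc of positive radius, and their intersection is a section.
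\end{proof}

\begin{corollary}\label{cor.disc}
Suppose $X$ contains no disc. Let $\eta$ be a section of $\fh\otimes\OO_Y$ on an open $U\subseteq Y$ such that $\res\xi(\eta)=0$ above $U$. Then $\eta_Y=0$ on $U$.
\end{corollary}
\begin{proof}
Otherwise $\eta_Y$ has a non-constant integral curve $\phi$, defined on a small disc. By Lemma \ref{lem.theta}(1) and functoriality, $\theta$ vanishes identically for $\phi^*X$. By Lemma \ref{lem.trivial}, the map $\phi$ lifts to $X$ near the origin.
\end{proof}

\section{The comparison isomorphism}\label{s.comparison}

\subsection{Compatibility with brackets}
We keep the notation of \S\ref{ss.xi}, with $x\in X(C)$. The next argument follows a familiar pattern from regularity theory, going back to Campanato: bound the oscillation, subtract a linear term, and bound the oscillation again.

\begin{proposition}\label{prop.derivative}
Let $\natural\neq\infty$, and let $W$ be a finite dimensional right representation of $K$ over $\QQ_p$. Let $F$ be a section of $W\otimes\OO^\natural$ on $X$ with $F(x'k)=F(x')\cdot k$. Then, for $\eta\in\fh$,
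\[ \lim_{l\to\infty}p^{-l}\bigl(F(\exp(p^l\eta)x)-F(x)\bigr)=F(x)\cdot\xi_x(\eta)^\natural. \]
\end{proposition}
\begin{proof}
On $X_n$ the function $F-F(x)$ is $K_{j(n)}$-invariant up to $O(p^{0.9n})$, so to this precision it descends to $\DD_n$. By Lemma \ref{lem.osc}(1), it is $O(p^{0.9n})$ on $X_{n+1}$. Shifting the index, $F-F(x)=O(p^{0.9n})$ on $X_n$.

Now consider
\[ E=F-F(x)-F(x)\cdot\lambda_n^\natural, \]
which is defined on $X_n$ up to $O(p^{1.8n})$ and vanishes at $x$. For $k\in K_{j(n)}$,
\[ E(x'k)-E(x')=(F(x')-F(x))\cdot(k-1)+F(x)\cdot(k-1-\log k)=O(p^{1.8n}). \]
By Lemma \ref{lem.osc}(1) again, $E=O(p^{1.8n})$ on $X_{n+1}$. We may assume $\eta\in\fk'$. Evaluate $E$ at $\exp(p^{n+c}\eta)x$ and use \eqref{eq.key}.
\end{proof}

\begin{theorem}\label{thm.bracket}
For any tower and any symmetry group, the $\Be$-linear extension $\xi\colon\fh\otimes\Be\to\fg\otimes\Be$ is a homomorphism of Lie algebras.
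\end{theorem}
\begin{proof}
Apply Proposition \ref{prop.derivative} to $F=\xi^\natural$, where $W=\Hom(\fh,\fg)$ and $w\cdot k=\Ad(k)^{-1}\circ w$. By \eqref{eq.equiv}, the left side is $-\xi_x^\natural\circ\ad\eta$. The right side is $-\ad(\xi_x(\eta)^\natural)\circ\xi_x^\natural$. So $\xi_x[\eta,\eta']-[\xi_x\eta,\xi_x\eta']$ vanishes at every closed point $\natural\neq\infty$, and hence is zero.
\end{proof}

\subsection{Exchanging the towers}
Suppose now that $X$ is a twin tower. We view $X\to Y'$ as a tower for the right action $x\cdot\gamma=\gamma^{-1}x$, with symmetry group $K$ acting by $k\cdot x=xk^{-1}$. Proposition \ref{prop.xi} gives a morphism $\xi'\colon X\to\Hom(\fg,\fh)\otimes\UU$.

\begin{theorem}\label{thm.inverse}
The maps $\xi$ and $\xi'$ are inverse isomorphisms between $\fh\otimes\Be$ and $\fg\otimes\Be$.
\end{theorem}
\begin{proof}
Fix $x\in X(C)$. Let $X'_m\to\DD'_m\subset Y'$ and $\lambda'_m$ be the objects of \S\ref{ss.xi} for the second tower. We first compare the two systems of neighborhoods of $x$. We claim that there is a constant $e\geq c$ such that, for large $m$,
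\begin{equation}\label{eq.nested}
X'_m\subseteq X_{n+2},\qquad\text{where } n=j(m)-e.
\end{equation}

The $X'_m$ are nested quasi-compact opens with intersection $\{x\}$. For large $m$ they therefore lie above $\DD\subset Y$, and the coordinates $z$ are functions on them. Say $z$ is divisible by $p^{M_m}$ on $X'_m$. By \eqref{eq.action}, $z$ is invariant under $K'_{j(m)}$ modulo $p^{j(m)-c_1}$, for a constant $c_1$. To this precision it descends to $\DD'_m$. Lemma \ref{lem.osc}(2) shows that we may take
\[ M_{m+1}=\min(M_m+1,\ j(m)-c_1-a). \]
Since $j(m+1)\leq j(m)+1$, the difference $j(m)-M_m$ is bounded above. So, for a suitable $e\geq c$, the set $X'_m$ lies above $\DD_{n+2}$. The intersection $X'_m\cap X_{n+2}$ is then open and closed in $X'_m$, and it contains $x$. It is stable under $K'_{j(m)}$ by Lemma \ref{lem.stable}. As $\DD'_m$ is connected, it is all of $X'_m$. This proves \eqref{eq.nested}.

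Fix $\natural\neq\infty$. By \eqref{eq.nested} we may consider, on $X'_m$,
\[ E=\lambda_n^\natural+\xi_x^\natural\circ(\lambda'_m)^\natural. \]
It is defined up to $O(p^{1.8n})=O(p^{1.62m})$, and it vanishes at $x$. For $\gamma\in K'_{j(m)}$ we have $\lambda'_m(\gamma x')=\lambda'_m(x')-\log\gamma$. Together with \eqref{eq.key}, this shows that $E$ is $K'_{j(m)}$-invariant up to $O(p^{1.62m})$. By Lemma \ref{lem.osc}(1), applied on $\DD'_m$, we get $E=O(p^{1.62m})$ on $X'_{m+1}$.

Let $\zeta\in\fk$ and $k=\exp(p^{m+c'}\zeta)$, where $c'$ is the constant of Lemma \ref{lem.stable} for the second tower. Then $xk^{-1}\in X'_{m+2}$, and
\[ \lambda_n(xk^{-1})=-\log k,\qquad\lambda'_m(xk^{-1})=\xi'_x(\log k)+O(p^{1.8m}). \]
Hence $p^{m+c'}(\xi_x\xi'_x\zeta-\zeta)^\natural=O(p^{1.62m})$. Letting $m\to\infty$ and varying $\natural$ gives $\xi_x\xi'_x=1$. By symmetry, $\xi'_x\xi_x=1$.
\end{proof}

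\begin{remark}
The lattice $\xi^{-1}(\fg\otimes\Bp)$ is $K$-invariant, so it descends to $Y$. Together with the trivial isocrystal $\fh\otimes\Qpbreve$, it is a neutral admissible pair in the sense of \cite[\S7]{HK2}. Its \'etale realization is the adjoint local system of $X$.
\end{remark}

\section{Uniformization by local Shimura varieties}\label{s.unif}

We use the following facts from \cite[Lectures 19, 23 and 24]{SW20}, in the conventions of \cite[\S8]{HK2}. The space $\MM_b$ parameterizes modifications at $\infty$ from the $G$-bundle $\mathcal{E}_b$ to the trivial $G$-bundle. For $[\mu]$ minuscule, the locus $\MM_{b,[\mu]}$ of modifications of type $[\mu]$ is closed. The Hodge period map, from its quotient by a compact open subgroup of $G(\QQ_p)$ to the flag variety, is \'etale. If $b$ is basic, the same holds for $G_b(\QQ_p)$ and the Hodge--Tate period map.

\subsection{Proof of Theorem \ref{main.A}}

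\begin{proposition}\label{prop.unif}
Let $X\to Y$ be a tower satisfying \eqref{eq.standing}, with symmetry group $K'$. Suppose that $\xi$ is invertible and that $\xi^{-1}$ has entries in $\UU$. Then the conclusions of Theorem \ref{main.A} that do not involve $Y'$ hold.
\end{proposition}
\begin{proof}
Formation of the radical commutes with field extension, so $\xi$ matches the radicals at every geometric point. It therefore induces $\bar\xi\colon X\to\mathcal{T}(\Be)$, where $\mathcal{T}$ is the $\QQ_p$-scheme of Lie algebra isomorphisms $\bar\fh\to\bar\fg$.

As $\QQ_p$ is algebraically closed in $B_e$, the composite to $\pi_0(\mathcal{T})(\Be)$ is a locally constant map to $\pi_0(\mathcal{T})(\QQ_p)$. It is constant by \eqref{eq.standing} and \eqref{eq.equiv}. So $\bar\xi$ lands in a geometrically connected component $\mathcal{T}^\circ$. This is a bitorsor under $G$ and $H=\Aut(\bar\fh)^\circ$. Since $K'$ preserves it, $K'$ acts on $\bar\fh$ through $H(\QQ_p)$.

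By Steinberg's theorem there is a point $\iota\in\mathcal{T}^\circ(\Qpbreve)$. Put $b=\iota\circ\sigma(\iota)^{-1}\in G(\Qpbreve)$, where $\sigma$ is the Frobenius. Then $\iota$ identifies the trivial isocrystal $\bar\fh\otimes\Qpbreve$ with the adjoint isocrystal of $b$. Thus $b$ is basic, $G_b=H$, and the adjoint bundle of $\mathcal{E}_b$ is $\bar\fh\otimes\OO$. Under this identification, a modification from $\mathcal{E}_b$ to the trivial bundle is a point of $\mathcal{T}^\circ(\Be)$. So $\bar\xi$ is a map $f\colon X\to\MM_b$, and it is equivariant by \eqref{eq.equiv}.

At each geometric point, $\bar\xi$ and its inverse have at most simple poles. Hence the type of the modification has weights in $\{-1,0,1\}$ on $\bar\fg$, that is, it is minuscule. The adjoint group $G$ has finitely many minuscule classes, and each defines a closed $K$-stable subset of $X$. As $Y$ is connected, the type is a constant $[\mu]$. Put $\MM=\MM_{b,[\mu],C}$.

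The images of $K$ and $K'$ in $G(\QQ_p)$ and $H(\QQ_p)$ are open. The composite of $Y\to\MM/K$ with the Hodge period map is a $K'$-equivariant map from $Y$ to a flag variety of $H_C$. The vector fields coming from $\fh$ span every tangent space of this flag variety. So the composite is a submersion, and $Y\to\MM/K$ is smooth.

If $\fg$ is semisimple, then $K\to G(\QQ_p)$ has finite kernel, and $X$ is finite \'etale over $Y\times_{\MM/K}\MM$. A fiber of $f$ over a $C$-point is then finite \'etale over a fiber of $Y\to\MM/K$, so it is a smooth rigid analytic variety. If $X$ contains no disc, these fibers have dimension zero, and $f$ is \'etale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.A}]
Proposition \ref{prop.unif} applies by Theorems \ref{thm.bracket} and \ref{thm.inverse}. The map $Y'\to K'\backslash\MM$ is smooth by the same argument, using the action of $K$ and the Hodge--Tate period map.
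\end{proof}

\subsection{Proof of Corollary \ref{main.B}}

\begin{proof}[Proof of (1)]
Shrink $K$ so that \eqref{eq.standing} holds, and apply Theorem \ref{main.A}. Suppose $[\mu]$ were trivial on a simple factor of $G$. The corresponding factor of $\MM$ would be totally disconnected, with a non-trivial action of $K$ on every orbit. This is impossible because $X$ is connected and $f$ is equivariant.

Since $Y\to\MM/K$ is smooth, the flag variety has dimension at most one. So $G$ is simple, the flag variety is $\mathbb{P}^1$, and $f$ is \'etale. Thus $G$ is the restriction of scalars of a form of $\mathrm{PGL}_2$ over a finite extension $F$, and $[\mu]$ is non-trivial at exactly one embedding of $F$. It follows that one of $G$ and $G_b$ comes from the split form and the other from the quaternion division algebra. These are the adjoint Lubin--Tate and Drinfeld data.
\end{proof}

\begin{proof}[Proof of (2)]
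Suppose $X\subseteq\MM_{b,[\mu],C}$ is such a twin tower. Shrinking $X$ and $K'$, we may assume that $Y$ is connected. Let $\mathcal{A}$ be the bundle of Lie algebras attached to $\mathcal{E}_b$ and $\bar\fg$. Let $\mathfrak{a}$ be its free $B_e$-module of sections away from $\infty$. The universal modification gives a $K$-equivariant isomorphism $\alpha\colon\mathfrak{a}\otimes_{B_e}\Be\to\bar\fg\otimes\Be$ on $X$.

The isomorphism $\alpha^{-1}\bar\xi$ is $K$-invariant. By Corollary \ref{cor.perfectoid}, it is constant on a small polydisc $U\subseteq Y$. We use it to identify $\mathfrak{a}$ with $\bar\fh\otimes B_e$. Inside $\mathfrak{a}\otimes_{B_e}B_{\mathrm{dR}}$ we now have the following lattices: the completion $L$ of $\mathcal{A}$ at $\infty$, the lattice $L'=\bar\fh\otimes B^+_{\mathrm{dR}}$, and the lattices $L_y=\alpha^{-1}(\bar\fg\otimes B^+_{\mathrm{dR}})$ for $y\in U(C)$. Each of them is the direct sum of its intersections with the simple ideals. We show that $L=L'$, working in one simple ideal at a time.

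The $L_y$ are in a fixed minuscule position relative to $L$, and the associated parabolic subalgebras of $L/tL$ are Zariski dense in their flag variety. If the position is trivial, then $L_y=L$ for all $y$. Otherwise $L_y$ is not constant, and the image of $tL_y$ in $L/tL$ is the nilradical of the associated parabolic. These nilradicals span a non-zero ideal, hence all of $L/tL$. By Nakayama's lemma, $L=t\sum_yL_y$. In both cases, $L$ is determined by the family $(L_y)$.

The same reasoning applies to $L'$, because the period map given by Theorem \ref{main.A} is smooth. So $L=L'$. Then $\mathcal{A}$ is the trivial vector bundle $\bar\fh\otimes\OO$, and $b$ is basic, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main.D}}

\begin{proof}
Let $\eta\in\fh$ be non-zero. Since $Y$ is connected and the action has finite kernel, $\eta_Y$ does not vanish on any non-empty open subset. By Corollary \ref{cor.disc}, the $K$-stable open subset of $X$ where $\xi(\eta)\neq0$ is dense. Choosing such an $\eta$ in each simple ideal of $\fh$, we obtain a dense open $X^\circ\subseteq X$ on which $\xi$ kills no simple ideal.

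The simple ideals remain simple over the fraction field of $B_e$, in which $\QQ_p$ is algebraically closed. By Theorem \ref{thm.bracket}, $\xi$ is therefore an injective homomorphism at each geometric point of $X^\circ$. So the $\QQ_p$-variety of embeddings $\fh\to\fg$ is non-empty, and it has a point over $\Qpbar$.

Suppose the dimensions are equal. Then $\fg$ is semisimple, and $\xi$ is an isometry for the Killing forms on $X^\circ$. This is a closed condition, so it holds on $X$. The adjoint of $\xi$ for the Killing forms is then an inverse of $\xi$ with entries in $\UU$. We conclude by Proposition \ref{prop.unif}.
\end{proof}

\section{The Lie correspondence}\label{s.lie}

In this section we prove Theorem \ref{main.C}. Part (1) follows from Theorems \ref{thm.bracket} and \ref{thm.inverse}, together with Lemma \ref{lem.theta}(1). That lemma also shows that $X$ is minimal at $x$ if and only if $\fh_C\to T_yY$ is surjective and $\theta_x$ is injective.

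\subsection{Irredundant towers are generically minimal}

\begin{proof}[Proof of Theorem \ref{main.C}(2)]
The rank of $\res\xi$ is lower semicontinuous and at most $\dim Y$, so the locus of equality is open. Any non-empty open subset of $Y$ contains a non-empty open $U$ on which both $\res\xi$ and the map $\fh\otimes\OO_U\to T_U$ have constant rank.

The image of the latter map is involutive. If it were a proper subbundle, the Frobenius theorem would give a non-constant function on a small polydisc killed by all the $\eta_Y$. This function would be fixed by an open subgroup of $K'$, so it would be bi-analytic. Thus $\fh\otimes\OO_U\to T_U$ is surjective.

By \eqref{eq.equiv}, the kernel of $\res\xi$ defines a $K$-invariant map to a Grassmannian of $\fh$. It therefore descends to an analytic subbundle of $\fh\otimes\OO_U$. By Corollary \ref{cor.disc}, this subbundle maps to zero in $T_U$. So $\res\xi$ has rank $\dim U$.
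\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop.unique}
Two pointed twin towers that are minimal at their base points and have isomorphic twin data are locally isomorphic.
\end{proposition}
\begin{proof}
Call the towers $X^{(1)}$ and $X^{(2)}$. We identify their twin data with $(\fg,\fh,\xi_0)$, and put $d=d(\xi_0)$. After shrinking, both towers have the same groups $K=\exp\fk$ and $K'=\exp\fk'$. On each base, $\fh_C$ acts transitively by vector fields near the base point, with stabilizer $\ker(\res\xi_0)$. So we may identify the two bases, $K'$-equivariantly, with one small polydisc $Y$ with center $y$. We may assume that both towers are minimal above all of $Y$. The orbit $K'y$ is Zariski dense in $Y$.

\emph{The lattices agree.} Let $\Lambda_i=(\xi^{(i)})^{-1}(\fg\otimes\Bp)$, a $K'$-equivariant family of lattices on $Y$. At each geometric point $\det\xi^{(i)}\in\QQ_p^\times$. So the elementary divisors of $\Lambda_i$ relative to $\fh\otimes\Bp$ are $t^{-1}$ and $t$, each $d$ times, and otherwise $1$.

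A family of this type determines subbundles $A_i\subseteq B_i\subseteq\fh\otimes\OO$, namely the reductions of $t\Lambda_i$ and of $\Lambda_i\cap(\fh\otimes\Bp)$. This is the Bialynicki-Birula map \cite[\S5]{HK2}. The two resulting analytic maps from $Y$ to the flag variety agree on $K'y$, so they are equal. Given the flag $A\subseteq B$, a lattice of this type is determined by a lift of $A$ modulo $t^2$, taken up to $tB$. Thus the lattices with this flag form a torsor under $\Hom(A,(\fh\otimes\OO)/B)$. The difference of $\Lambda_1$ and $\Lambda_2$ is a section of this analytic vector bundle that vanishes on $K'y$. Hence $\Lambda_1=\Lambda_2=:\Lambda$.

\emph{The adjoint towers agree.} The Lie algebra isomorphisms $\fh\otimes\Be\to\fg\otimes\Be$ that carry $\Lambda$ to $\fg\otimes\Bp$ form a torsor over $Y$ under $\Gamma=\Aut(\fg)(\QQ_p)$. Let $Z$ be the center of $K$. Via $\xi^{(i)}$, each $X^{(i)}/Z$ is a reduction of this torsor to $\Ad K$. The relative position of the two reductions is a continuous map from $Y$ to the totally disconnected space $\Ad K\backslash\Gamma/\Ad K$. It is trivial at $y$, hence everywhere. So we obtain an equivariant identification $X^{(1)}/Z=X^{(2)}/Z=:\bar X$, under which $\xi^{(1)}=\xi^{(2)}$.

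\emph{The central difference is trivial.} The lifts of this identification to an isomorphism of $K$-torsors form a $K'$-equivariant $Z$-torsor
\[ P=(X^{(1)}\times_{\bar X}X^{(2)})/K\to Y. \]
By the functoriality in Proposition \ref{prop.xi}, the map $\xi$ for $P$ is $\xi^{(2)}-\xi^{(1)}=0$. The vector fields $\eta_Y$ span $T_Y$, so $\theta=0$ for $P$ by Lemma \ref{lem.theta}(1). By Lemma \ref{lem.trivial}, $P$ has a section through its base point over a smaller polydisc. The stabilizer of this polydisc in $K'$ moves the section by a homomorphism to $Z$. The derivative of this homomorphism is the map $\xi$ for $P$, which is zero. So an open subgroup of $K'$ fixes the section, and the section is the required local isomorphism.
\end{proof}

\subsection{Existence}
The Lie algebras in a twin datum need not be algebraic. We use the following equivariant form of Ado's theorem, whose proof follows \cite[\S7]{Bou}. Let $\fn$ be the largest nilpotent ideal of $\fg$, and put $\fg_1=[\fg,\fg]+\fn$ and $A=\Aut(\fg)^\circ$.

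\begin{lemma}\label{lem.ado}
The group $A$ acts trivially on $\fg/\fg_1$. There is a faithful finite dimensional representation $V$ of $\fg$, with a compatible algebraic action of $A$, on which $\fn$ acts nilpotently.
\end{lemma}
\begin{proof}
A derivation of $\fg$ agrees with an inner derivation on a Levi subalgebra, and it carries the radical into $\fn$. So it is the sum of an inner derivation and one with image in $\fn$. This gives the first claim.

By Ado's theorem, there is a faithful representation, of dimension $m$ say, on which $\fn$ acts nilpotently. Let $J\subset U(\fg)$ be the annihilator of its semisimplification. It contains $\fn$, so it is stable under all derivations of $\fg$, and hence under $A$. Take $V=U(\fg)/J^m$.
\end{proof}

\begin{proposition}\label{prop.exist}
Every twin datum $(\fg,\fh,\xi_0)$ comes from a pointed twin tower that is minimal at its base point.
\end{proposition}
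\begin{proof}
Choose $V$ as in Lemma \ref{lem.ado}. In this proof, $G\leq\GL(V)$ denotes the smallest algebraic subgroup whose Lie algebra contains $\fg$. The subalgebra $\fg_1$ is the Lie algebra of a connected normal algebraic subgroup $G_1$. The quotient $Q=G/G_1$ is commutative, and $A$ acts trivially on it.

As in Proposition \ref{prop.unif}, $\xi_0$ is a $B_e$-point of an $A$-torsor over $\QQ_p$. Twisting by this torsor gives a representation $W$ of $\fh$ and groups $H_1\leq H\leq\GL(W)$ with $H/H_1=Q$. The point $\xi_0$ identifies $W\otimes B_e$ with $V\otimes B_e$, and $H_{B_e}$ with $G_{B_e}$, compatibly with the maps to $Q$. We make these identifications.

Choose sufficiently small lattices $\fk\subset\fg$ and $\fk'\subset\fh$ with the same image in $\Lie Q$. Put $K=\exp\fk$ and $K'=\exp\fk'$. Define
\[ \mathcal{G}=\exp\{v\in\fg\otimes\Bp : v\bmod t\in\fk\otimes\OO^+\}\subseteq G(\Bp), \]
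and define $\mathcal{H}\subseteq H(\Bp)$ in the same way. The exponential, logarithm and Campbell--Hausdorff series converge modulo each power of $t$, so these are sheaves of groups. Our twin tower is
\[ X=G(\Be)\cap\mathcal{H}\mathcal{G}\ \subseteq\ G(\mathbb{B}_{\mathrm{dR}}), \]
with base point $1$. The groups $K'$ and $K$ act by left and right multiplication. We show that $X/K$ is a smooth rigid analytic variety of dimension $d(\xi_0)$. The statement for $K'\backslash X$ then follows by symmetry, using $g\mapsto g^{-1}$.

Let $\fp=\ker(\res\xi_0)$ and $\mathfrak{m}=(\fh\otimes\Bp)\cap(\fg\otimes\Bp)$. An element $\exp w$ of $\mathcal{H}$ preserves the lattice $V\otimes\Bp$ if and only if $w$ does, that is, if and only if $w\in\mathfrak{m}$. Since $\xi_0$ has at most a simple pole, this means that $w\bmod t\in\fp\otimes\OO$. So the $\mathcal{H}$-orbit of the base point of the $\Bp$-affine Grassmannian $\Gr_G$ is
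\[ D=\exp(\fk'\otimes\OO^+)\big/\exp\bigl((\fk'\otimes\OO^+)\cap(\fp\otimes\OO)\bigr). \]
This is a closed polydisc of dimension $d(\xi_0)$.

The map $G(\Be)\to\Gr_G$ is a $G(\QQ_p)$-torsor over an open subfunctor. For $G$ not necessarily reductive, this is shown in \cite[\S4.2 and \S8.1]{HK2}. Let $\widetilde X$ be the preimage of $D$. Its image in $Q(\mathbb{B}_{\mathrm{dR}})$ lies in $Q(\Be)\cap Q(\Bp)=Q(\QQ_p)$. Let $\widetilde X_0\subseteq\widetilde X$ be the part that maps into the image of $K$ in $Q(\QQ_p)$. It is a torsor over an open subset of $D$ under $KG_1(\QQ_p)$, a group in which $K$ is open. Hence $\widetilde X_0/K$ is \'etale over $D$. By our choice of lattices, $X\subseteq\widetilde X_0$. It remains to see that this inclusion is open.

Let $g$ be a point of $\widetilde X_0$ with values in a perfectoid space $S$. Locally on $S$, write $g=ha$ with $h\in\mathcal{H}$ and $a\in G(\Bp)$. The image of $a$ in $Q(\Bp)$ lies in the image of $\mathcal{G}$, and $\fg$ contains $\Lie G_1$. It follows that $a\in\mathcal{G}$ if and only if $a\bmod t$ lies in the open subgroup $\exp(\tilde\fk\otimes\OO^+)$ of $G_C$. Here $\tilde\fk$ is a small lattice in $\Lie G$ with $\tilde\fk\cap\fg=\fk$.

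The other factorizations of $g$ replace $a$ by $\exp(-w)a$, where $w\in\mathfrak{m}$ and $\exp w\in\mathcal{H}$. The conditions $\exp w\in\mathcal{H}$ and $\exp(-w)a\in\mathcal{G}$ depend only on the class of $w$ in the affine space $\mathfrak{m}/t\mathfrak{m}$ over $S$, and they define an open subset of it. The locus where $g\in X$ is the image of this subset in $S$, so it is open. Thus $X$ is a twin tower.

Finally, apply Proposition \ref{prop.derivative} at $x=1$ to $F(g)=g^\natural\in\End(V)\otimes\OO^\natural$. The left side is $\xi_0(\eta)^\natural$ and the right side is $\xi_1(\eta)^\natural$. So the twin datum at the base point is $(\fg,\fh,\xi_0)$, and $X$ is minimal there.
\end{proof}

The assignment in Theorem \ref{main.C}(3) is well defined by the functoriality in Proposition \ref{prop.xi}. It is injective by Proposition \ref{prop.unique} and surjective by Proposition \ref{prop.exist}. This completes the proof of Theorem \ref{main.C}.

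\end{document}
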